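\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\plov}{\operatorname{plov}}
\newcommand{\lplov}{\underline{\operatorname{plov}}}
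\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ld}{\operatorname{Ld}}
\newcommand{\Tdeg}{\operatorname{Tdeg}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Division algebras of fractional transcendence degree]{Polynomial volume growth and division algebras of fractional transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational self-map of a projective variety with function field $K$, and put $\sigma=f^*$. We prove that the polynomial volume growth of $f$ is an invariant of the division algebra $K(t;\sigma)$, namely
\[
\Tdeg K(t;\sigma)=\plov(f)+1,
\]
where $\Tdeg$ is the Gelfand--Kirillov transcendence degree. A parallel formula computes Zhang's lower transcendence degree. The proof converts mixed degrees of iterates of $f$ into an isoperimetric inequality. We use it to show that the dimension of a noncommutative function field need not be an integer: every $\delta\in\{41/2,\,43/2,\ldots\}$ is both the Gelfand--Kirillov transcendence degree and the lower transcendence degree of a division algebra with centre $\bC$. This division algebra is the quotient ring of a finitely generated simple noetherian domain of Gelfand--Kirillov dimension $\delta$.
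\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\bk$. Its characteristic is arbitrary in the general results, and $\bk=\bC$ in the examples. Dimensions of vector spaces are taken over $\bk$, and a \emph{subframe} of an algebra is a finite-dimensional subspace containing $1$.

Consider a birational self-map $f$ of a normal projective variety $X$ of dimension $d\ge1$, polarized by an ample divisor $H$. The classes $H_m\coloneqq(f^m)^*H$ are nef and big on suitable birational models of $X$, and we intersect them there. The closure $\Gamma_n\subseteq X^n$ of the set of orbit segments of length $n$ has volume
\[
\Vol(\Gamma_n)=(H_0+\cdots+H_{n-1})^d .
\]
The \emph{polynomial volume growth} of $f$ (see \cite{CPR21,LOZ25}) and its lower variant are
\[
\plov(f)\coloneqq\limsup_{n\to\infty}\log_n\Vol(\Gamma_n),\qquad
\lplov(f)\coloneqq\liminf_{n\to\infty}\log_n\Vol(\Gamma_n).
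\]

For an automorphism of zero entropy these numbers agree, and $\plov(f)+1$ is an integer. It is the Gelfand--Kirillov dimension of the twisted homogeneous coordinate ring of $f$ \cite{AVdB90,Keeler00,LOZ25}. Hu and Jiang \cite{HJ26} identified $\plov(f)-d$, in the unipotent case, with the degree of the polynomial $(m_1,\ldots,m_d)\mapsto H_{m_1}\cdots H_{m_d}$. They deduced a sharp lower bound and a gap principle, and related the latter to the search for restrictions on the dimensions of noncommutative algebras. For birational maps of surfaces, Rogalski \cite{Rogalski09} showed that the corresponding graded algebras have dimension $3$, $4$, $5$ or $\infty$.

All these algebras are orders in the skew field $K(t;\sigma)$, where $K=\bk(X)$, $\sigma=f^*$, and $tg=\sigma(g)t$ for $g\in K$. The Gelfand--Kirillov dimension of an order, however, is not a birational invariant. For instance, when $\sigma(x)=x+1$, the domains $\bC[x][t^{\pm1};\sigma]$ and $\bC[x,(x+m)^{-1}:m\in\bZ][t^{\pm1};\sigma]$ have the same quotient ring, but their dimensions are $2$ and $3$.

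There are two standard growth-theoretic notions of dimension for a division algebra $D$ itself. The \emph{Gelfand--Kirillov transcendence degree} \cite{GK66,Zhang96} is
\[
\Tdeg D\coloneqq\sup_V\,\inf_{b\in D^\times}\,\limsup_{n\to\infty}\,\log_n\dim(\bk+bV)^n ,
\]
with $V$ running over the subframes of $D$. Zhang's \emph{lower transcendence degree} $\Ld D$ \cite{Zhang98} is, for $D\ne\bk$, the supremum of the $\delta\ge1$ for which some subframe $V$ and some $c>0$ satisfy the \emph{volume difference inequality}
\begin{equation}\label{eq:VDI}
\dim VW\ge\dim W+c\,(\dim W)^{1-1/\delta}
\end{equation}
for all nonzero finite-dimensional subspaces $W\subseteq D$. Both invariants extend the transcendence degree of fields. They have been computed for many classes of division algebras \cite{GK66,Zhang96,Zhang98,FSS}; see also \cite{Bell12,DAdderio09}. Although every real number $\ge2$ is the Gelfand--Kirillov dimension of some algebra \cite{BK76}, we know of no earlier division algebra for which $\Tdeg$ or $\Ld$ is finite and not an integer. Our main result provides such division algebras.

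\begin{theorem}\label{thm:main}
Let $\ell\ge0$ be an integer. There is a finitely generated simple noetherian domain $A$ over $\bC$ whose quotient division algebra $D$ has centre $\bC$ and satisfies
\[
\Ld D=\Tdeg D=\GK A=\frac{41}{2}+\ell .
\]
\end{theorem}

The lower bound in Theorem~\ref{thm:main} concerns every finite-dimensional subspace of $D$, so it cannot be read off from the growth of one order. It comes from our second theorem, which computes both transcendence degrees for every birational map. Define the \emph{maximal mixed degree}
\[
\Phi_n(f)\coloneqq\max\{H_{m_1}\cdots H_{m_d}\,:\,0\le m_1,\ldots,m_d\le n\}.
\]

\begin{theorem}\label{thm:formula}
For every birational self-map $f$ of $X$, the following hold in $\bR\cup\{\infty\}$:
\begin{align*}
\Tdeg K(t;\sigma)&=1+\plov(f)=1+d+\limsup_{n\to\infty}\log_n\Phi_n(f),\\
\Ld K(t;\sigma)&=1+\lplov(f)=1+d+\liminf_{n\to\infty}\log_n\Phi_n(f).
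\end{align*}
In particular, the $\bk$-algebra $K(t;\sigma)$ determines $\plov(f)$.
\end{theorem}

The equalities on the right extend the formula of Hu and Jiang to birational maps, whose mixed degrees need not be polynomial. By Hu's volume estimate \cite{Hu26}, the numbers in Theorem~\ref{thm:formula} are finite when $f$ has zero entropy. For automorphisms, the theorem makes the bounds and the gap principle of \cite{HJ26} into statements about division algebras.

\begin{corollary}\label{cor:aut}
Let $f$ be an automorphism of $X$ with $H_n\cdot H^{d-1}\asymp n^k$. Then
\[
\Ld K(t;\sigma)=\Tdeg K(t;\sigma)=\plov(f)+1\ge d+1+\frac{k(k+2)}4 .
\]
Every Ore domain whose quotient division algebra contains $K(t;\sigma)$ has Gelfand--Kirillov dimension at least $\plov(f)+1$.
\end{corollary}

\begin{remark}
We outline the proof of Theorem~\ref{thm:formula}. A greedy procedure, guided by intersection numbers, selects boundedly many functions $g_1,\ldots,g_s\in K$. They are words of length $O(n)$ in fixed generators of $K(t;\sigma)$, and their monomials with exponents below $n^\varepsilon$ are linearly independent and roughly $n^d\Phi_n(f)$ in number (Proposition~\ref{prop:greedy}). Since the $g_i$ commute, the linear Pl\"unnecke inequality of Lecouvey \cite{Lecouvey14}, proved by the method of Petridis \cite{Petridis12}, forces an almost invariant subspace of $K$ to be at least that large. The grading by powers of $t$ contributes one more factor of $n$.
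\end{remark}

\begin{remark}
The algebra $A$ in Theorem~\ref{thm:main} consists of differential-difference operators. The underlying birational map is a skew product over a unipotent automorphism of the third fibre power of the Legendre family of elliptic curves. Its multiplier restricts to a modular unit on each torsion multisection of odd order. As in the work of Kubert--Lang \cite{KL81} and Hindry--Silverman \cite{HS88}, the orders of such units at the cusps are explicit functions on a circle, with mean zero. Along an orbit these orders add up like a quadratic Weyl sum, whose typical size is $n^{1/2}$. This is the source of the half-integer. The derivations serve to make the centre trivial.
\end{remark}

We write $a\ll b$ if $a\le Cb$ for a constant $C$ independent of $n$.

\section{Isoperimetric inequalities in skew fields}\label{sec:iso}

This section contains the linear algebra needed later. Its goal is Proposition~\ref{prop:iso}.

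\subsection{Volume difference inequalities}

The first lemma is standard; compare \cite{Zhang96,Zhang98}.

\begin{lemma}\label{lem:basic}
Let $V$ be a subframe of a division algebra $D$, let $b\in D^\times$, and put $U=\bk+bV$.
\begin{enumerate}
\item We have $\dim U^{n+1}\ge\dim VU^n$ for all $n\ge0$.
\item If $V$ satisfies \eqref{eq:VDI}, then $\dim U^n\gg n^\delta$.
\item If $D$ is the quotient ring of an Ore domain $A$, then $\Ld D\le\Tdeg D\le\GK A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) holds because $bVU^n\subseteq U^{n+1}$. In (2), the numbers $a_n=\dim U^n\ge1$ therefore satisfy $a_{n+1}\ge a_n(1+ca_n^{-1/\delta})$, so that $a_{n+1}^{1/\delta}-a_n^{1/\delta}$ is bounded below by a positive constant. This also proves $\Ld D\le\Tdeg D$. For the last inequality, choose $b$ with $bV\subseteq A$.
\end{proof}

We shall use two reductions. First, multiplying $W$ on the right by a nonzero element changes neither $\dim W$ nor $\dim VW$. So we may move $W$ into any Ore domain $A$ with quotient ring $D$. Second, if $A$ has an exhaustive and separated filtration and $V,W\subseteq A$, then the spaces of leading terms satisfy $\gr V\cdot\gr W\subseteq\gr(VW)$. Hence
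\begin{equation}\label{eq:gr}
\dim\gr W=\dim W,\qquad\dim(\gr V\cdot\gr W)\le\dim VW .
\end{equation}

For $g\in D^\times$, the \emph{defect} of $W$ is $\partial_g(W)\coloneqq\dim(W+gW)-\dim W$. Clearly $\partial_{g^{-1}}(W)=\partial_g(W)$. The inclusion $W+ghW\subseteq W+g(W+hW)$ gives
\begin{equation}\label{eq:defect}
\partial_{gh}(W)\le\partial_g(W)+\partial_h(W).
\end{equation}

\subsection{Independent monomials}

We recall the linear Pl\"unnecke inequality together with its short proof.

\begin{lemma}[cf.~\cite{Lecouvey14,Petridis12}]\label{lem:plunnecke}
Let $U,W$ be nonzero finite-dimensional subspaces of a field $K\supseteq\bk$. If $\dim UW\le\alpha\dim W$, then $\dim U^n\le\alpha^n\dim W$ for all $n$.
\end{lemma}

\begin{proof}
Choose $0\ne W'\subseteq W$ minimizing $\beta=\dim UW'/\dim W'$. We claim that $\dim UW'S\le\beta\dim W'S$ for every finite-dimensional subspace $S\subseteq K$. Write $S=S'\oplus\bk g$ and $W''=\{h\in W':hg\in W'S'\}$. Then
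\[
\dim W'S=\dim W'S'+\dim W'-\dim W'' .
\]
Since $UW''g\subseteq UW'S'\cap UW'g$, we also have
\[
\dim UW'S\le\dim UW'S'+\dim UW'-\dim UW'' .
\]
As $\dim UW''\ge\beta\dim W''$, the claim follows by induction on $\dim S$. Applying it to the powers of $U$ gives $\dim U^n\le\dim U^nW'\le\beta^n\dim W'$.
\end{proof}

For the rest of this section and in Section~\ref{sec:volume}, fix nonconstant generators $h_1,\ldots,h_r$ of the field $K=\bk(X)$ over $\bk$, and put
\begin{equation}\label{eq:V}
V_0\coloneqq\Span(1,t,h_1,\ldots,h_r)\subseteq K(t;\sigma).
\end{equation}

\begin{definition}
An \emph{$n$-word} is a function $\sigma^m(h_i)^c=t^mh_i^ct^{-m}$ with $0\le m\le n$ and $1\le c\le n$. Functions $g_1,\ldots,g_s\in K$ are \emph{$j$-independent} if the $j^s$ monomials $g_1^{e_1}\cdots g_s^{e_s}$ with $0\le e_i<j$ are linearly independent over $\bk$.
\end{definition}

\begin{proposition}\label{prop:iso}
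Let $n,j,s\ge1$, and suppose that there are $j$-independent $n$-words $g_1,\ldots,g_s$. If a nonzero finite-dimensional subspace $W\subseteq K(t;\sigma)$ satisfies
\[
\dim V_0W\le(1+\eta)\dim W,\qquad\eta=\frac1{7s^2jn},
\]
then $\dim W\ge nj^s/6$.
\end{proposition}

\begin{proof}
Move $W$ into $K[t^{\pm1};\sigma]$ and take leading terms in $t$. By \eqref{eq:gr} we may assume that $W=\bigoplus_{i\in\bZ}W_it^i$ with $W_i\subseteq K$. Put $\omega_i=\dim W_i$ and $\omega=\dim W$.

The defects of $W$ under $t$ and under the $h_i$ are at most $\eta\omega$. By \eqref{eq:defect},
\[
\sum_i\partial_{g_l}(W_i)=\partial_{g_l}(W)\le3n\eta\omega\qquad(1\le l\le s).
\]
Since $tW=\bigoplus_i\sigma(W_i)t^{i+1}$, we also have
\[
\sum_i|\omega_{i+1}-\omega_i|=2\sum_i\max(0,\omega_i-\omega_{i+1})\le2\partial_t(W)\le2\eta\omega .
\]
Therefore the numbers
\[
\beta_i\coloneqq sj\sum_{l=1}^s\partial_{g_l}(W_i)+2\sum_{a=i}^{i+n-1}|\omega_{a+1}-\omega_a|
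\]
have sum at most $(3s^2jn+4n)\eta\omega\le\omega$. So there is an index $i$ with $\omega_i>0$ and $\beta_i\le\omega_i$.

For $U=\Span(1,g_1,\ldots,g_s)$ this gives $\dim UW_i\le(1+1/(sj))\omega_i$. By Lemma~\ref{lem:plunnecke}, $j^s\le\dim U^{sj}\le3\omega_i$. It also gives $\omega_a\ge\omega_i/2$ for $i\le a\le i+n$. Thus $\omega\ge n\omega_i/2\ge nj^s/6$.
\end{proof}

\section{Polynomial volume growth and mixed degrees}\label{sec:volume}

\subsection{Divisor classes attached to rational functions}

We work with Cartier divisor classes on normal projective models of $K$, and identify a class with its pullbacks to higher models. Write $M\preceq M'$ if $M'-M$ is pseudo-effective. Intersection numbers of nef classes are monotone for $\preceq$. The automorphism $\sigma$ acts on these classes and preserves nefness, the order, and intersection numbers.

For $g\in K$, let $[g]$ be the class of the polar divisor $\dv_\infty(g)$ on a model where $g$ is a morphism to $\bP^1$. It is nef, its square is zero, and
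\begin{equation}\label{eq:classes}
[g^c]=|c|\,[g]\quad(g\ne0),\qquad[g\pm g']\preceq[g]+[g'],\qquad[gg']\preceq[g]+[g'] .
\end{equation}
If $g_1,\ldots,g_d$ is a transcendence basis, then $[g_1]\cdots[g_d]=[K:\bk(g_1,\ldots,g_d)]$, and so $\sum[g_i]$ is big. In particular, $L\coloneqq\sum_{i=1}^r[h_i]$ is big. Any fixed class is dominated by a multiple of a big class. Applying $\sigma^m$, we obtain constants $C_0$ and $C_g$ such that
\begin{equation}\label{eq:compare}
H_m\preceq C_0\,\sigma^mL,\qquad\sigma^{m+1}L\preceq C_0\,\sigma^mL,\qquad[\sigma^mg]\preceq C_gH_m\qquad(m\in\bZ).
\end{equation}

\begin{lemma}\label{lem:extend}
If $g_1,\ldots,g_s$ are $j$-independent but $g_1,\ldots,g_s,g$ are not, then $[g]\preceq j\sum_{i=1}^s[g_i]$.
\end{lemma}

\begin{proof}
There is a relation $\sum_{a=0}^ep_ag^a=0$ with $e\ge1$ and $p_e\ne0$, in which each $p_a$ is a polynomial in the $g_i$ of degree less than $j$ in each variable. Take a model on which $g$ and the $g_i$ are morphisms, and put $\Xi=j\sum\dv_\infty(g_i)$. Then $\dv(p_a)+\Xi\ge0$ whenever $p_a\neq0$. Along a pole of $g$, the identity $p_eg=-\sum_{a<e}p_ag^{a-e+1}$ shows that the order of $p_eg$ is at least the smallest order of the $p_a$. Hence $\dv_\infty(g)\le\dv(p_e)+\Xi$.
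\end{proof}

\subsection{From mixed degrees to independent monomials}

We abbreviate $\Phi_n(f)$ to $\Phi_n$.

\begin{proposition}\label{prop:greedy}
There is a constant $C$ with the following property. If $n,j,s$ are positive integers with $j\ge C$ and $(Cj)^s\le n^d\Phi_n$, then there exist $j$-independent $n$-words $g_1,\ldots,g_s$.
\end{proposition}

\begin{proof}
The constants below do not depend on $n$, $j$ or $s$. Start with a transcendence basis $g_1,\ldots,g_d$ chosen among the $h_i$. Suppose that $j$-independent $n$-words $g_1,\ldots,g_a$ have been chosen, where $a\ge d$. Put
\[
M_a\coloneqq j\sum_{i=1}^a[g_i],\qquad\rho(g)\coloneqq\frac{[g]\cdot M_a^{d-1}}{M_a^d}.
\]
Since $[g_1]+\cdots+[g_d]$ is big, $\rho(h_i)=O(1/j)$ uniformly in $a$. So $\rho(h_i)\le1$ for all $i$ once $C$ is large.

Suppose first that some $n$-word has $\rho>1$. Let $g_{a+1}=\sigma^m(h_i)^c$ be such a word with $m+c$ minimal. If $c\ge2$, minimality gives $\rho(g_{a+1})\le c/(c-1)\le2$. If $c=1$, then $m\ge1$, and minimality together with \eqref{eq:compare} gives $\rho(g_{a+1})\le C_0r$. Since $\rho(g_{a+1})>1$, we have $[g_{a+1}]\not\preceq M_a$. So $g_1,\ldots,g_{a+1}$ are $j$-independent by Lemma~\ref{lem:extend}. Moreover, $[g_{a+1}]^2=0$ implies
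\[
M_{a+1}^d=\bigl(1+dj\,\rho(g_{a+1})\bigr)M_a^d .
\]
Thus $M_a^d\le(C_1j)^a$ at every stage of the procedure.

Suppose instead that every $n$-word has $\rho\le1$. Taking $c=n$ and using \eqref{eq:compare}, we get $nH_m\cdot M_a^{d-1}\le C_0rM_a^d$ for $0\le m\le n$. Let $m_1,\ldots,m_d$ realize $\Phi_n$, and put $M=n\sum_iH_{m_i}$. The Khovanskii--Teissier inequality \cite[Theorem~1.6.1 and Remark~1.6.5]{Laz04} yields
\[
n^d\Phi_n\le M^d\le\frac{(M\cdot M_a^{d-1})^d}{(M_a^d)^{d-1}}\le(dC_0r)^dM_a^d\le(dC_0r)^d(C_1j)^a .
\]
If $C$ is large, this contradicts the hypothesis unless $a\ge s$. So the procedure produces at least $s$ words.
\end{proof}

\begin{theorem}\label{thm:iso}
Let $p,\varepsilon>0$. Suppose that $n$ is sufficiently large and that $n^d\Phi_n\ge n^{p+2\varepsilon}$. Then, for every nonzero finite-dimensional subspace $W\subseteq K(t;\sigma)$,
\[
\dim V_0W\le(1+n^{-1-2\varepsilon})\dim W\quad\Longrightarrow\quad\dim W\ge n^{p+1}/6 .
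\]
\end{theorem}

\begin{proof}
Put $s=\lceil p/\varepsilon\rceil$ and $j=\lceil n^\varepsilon\rceil$, so that $j^s\ge n^p$. For large $n$ we have $j\ge C$,
\[
(Cj)^s\le(2C)^sn^{p+\varepsilon}\le n^d\Phi_n,\qquad\text{and}\qquad7s^2jn\le n^{1+2\varepsilon}.
\]
Now apply Propositions~\ref{prop:greedy} and~\ref{prop:iso}.
\end{proof}

\begin{corollary}\label{cor:VDI}
The subframe $V_0$ satisfies \eqref{eq:VDI} whenever $1\le\delta<1+d+\liminf\log_n\Phi_n$.
\end{corollary}

\begin{proof}
Choose $p,\varepsilon>0$ with $p+2\varepsilon<d+\liminf\log_n\Phi_n$ and $(p+1)/(1+2\varepsilon)\ge\delta$. Write $\dim V_0W=(1+\eta)\dim W$. Since $t$ is transcendental, $\eta>0$. If $\eta$ is small, Theorem~\ref{thm:iso} with $n=\lfloor\eta^{-1/(1+2\varepsilon)}\rfloor$ gives $\eta\ge c(\dim W)^{-1/\delta}$, with $c>0$ independent of $W$. After decreasing $c$, this inequality holds for the remaining values of $\eta$ as well.
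\end{proof}

\section{A skew product over the Legendre family}\label{sec:example}

In this section $\bk=\bC$. We construct the example in \S\ref{subsec:construction} and study it along torsion points in \S\ref{subsec:torsion}. The two resulting estimates are Propositions~\ref{prop:lower} and~\ref{prop:upper}.

\subsection{The birational map and the algebras}\label{subsec:construction}

Let $B=\bP^1\setminus\{0,1,\infty\}$, with coordinate $\lambda$ and function field $F=\bC(\lambda)$. Let $\cE\to B$ be the elliptic scheme
\[
y^2=x(x-1)(x-\lambda),
\]
with generic fibre $E$, origin $O$, and $2$-torsion point $T=(0,0)$. Put
\[
a\coloneqq x^2/\lambda,\qquad b\coloneqq y/x .
\]
The divisor of $a$ on $E$ is $4(T)-4(O)$. The poles of $b$ are $O$ and $T$, and they are simple. Translation by $T$ sends $x$ to $\lambda/x$, and hence sends $a$ to $1/a$.

On $Y\coloneqq\cE\times_B\cE\times_B\cE$, define
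\[
\tau(P_0,P_1,P_2)=(P_0+P_1,\,P_1+P_2,\,P_2),\qquad Q_m=P_0+mP_1+\binom m2P_2\quad(m\in\bZ).
\]
Then $Q_m\circ\tau=Q_{m+1}$. Viewed as integral linear forms, $Q_0,Q_1,Q_2$ are a basis of $\bZ^3$, and
\begin{equation}\label{eq:det}
\det(Q_i,Q_j,Q_k)=(j-i)(k-i)(k-j)/2 .
\end{equation}
Write $x_m,y_m,a_m,b_m$ for the pullbacks of $x,y,a,b$ by $Q_m$, and put $\Theta_m\coloneqq Q_m^*\cE[2]$.

Our birational map acts on the sixfold $Y\times\bP^1\times\bP^1$ by
\begin{equation}\label{eq:f}
f(P,w,u)=\bigl(\tau(P),\ a(P_0)\,w,\ u+b(P_0)\bigr).
\end{equation}
Let $K=\bC(Y)(w,u)$ and $\sigma=f^*$. Define $c_m\in\bC(Y)$ by $\sigma^mw=c_mw$. For $m\ge0$,
\begin{equation}\label{eq:iterates}
c_m=a_0\cdots a_{m-1},\qquad c_{-m}=(a_{-m}\cdots a_{-1})^{-1},\qquad\sigma^mu=u+b_0+\cdots+b_{m-1}.
\end{equation}

For $n\ge2$, let $Y_n\coloneqq Y\setminus\bigcup_{|m|\le n}\Theta_m$. The maps $Q_m$ with $|m|\le n$ embed $Y_n$ as a closed subvariety of a fibre power of $\cE\setminus\cE[2]$. So $Y_n$ is smooth and affine, and
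\[
R_0\coloneqq\bigcup_n\bC[Y_n]=\bC[B][x_m,y_m^{\pm1}:m\in\bZ].
\]
Each $Y_n$ is open in $Y_2$, so every ideal of $R_0$ is generated by its intersection with $\bC[Y_2]$. Hence $R_0$ and $R\coloneqq R_0[w^{\pm1}]$ are noetherian. The map $\sigma$ restricts to an automorphism of each.

The functions $\lambda,x_0,x_1,x_2$ are \'etale coordinates on every $Y_n$. Therefore the commuting derivations
\[
(v_1,\ldots,v_5)\coloneqq\Bigl(\frac{\partial}{\partial\lambda},\ \frac{\partial}{\partial x_0},\ \frac{\partial}{\partial x_1},\ \frac{\partial}{\partial x_2},\ w\frac{\partial}{\partial w}\Bigr)
\]
form an $R$-basis of the derivations of $R$. Let $\sD\coloneqq R\langle v_1,\ldots,v_5\rangle$. It is the union of the rings of differential operators of the varieties $Y_n\times\bG_m$, and $\sigma$ acts on it by conjugation.

Given $\ell\ge0$, adjoin central variables $z_1,\ldots,z_\ell$ to $\sD$, and let $\sigma$ multiply $z_i$ by the $i$-th prime number. We shall study the two algebras
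\begin{equation}\label{eq:A}
A\coloneqq\sD[z_1^{\pm1},\ldots,z_\ell^{\pm1}][t^{\pm1};\sigma],\qquad A_0\coloneqq R[u][t^{\pm1};\sigma].
\end{equation}
They are obtained from $R$ by iterated Ore and skew Laurent extensions, so they are noetherian domains. They are finitely generated, because $R$ is generated by finitely many $\sigma$-orbits.

\subsection{Torsion points and quadratic exponential sums}\label{subsec:torsion}

For each $e\in\bP^1(\bC)$, fix an extension of the valuation $\ord_e$ to $\overline F$. We call $0,1,\infty$ the \emph{cusps}. Let $\bT=\bR/\bZ$, write $\|\theta\|$ for the distance from $\theta$ to $\bZ$, and put
\[
\varphi(\theta)\coloneqq4\|\theta\|-1 .
\]
This function satisfies $\varphi(\theta+1/2)=-\varphi(\theta)$. In particular it has mean zero.

\begin{lemma}\label{lem:tate}
For each cusp $e$ there are a number $\kappa_e\ge0$ and a homomorphism $\vartheta_e\colon E(\overline F)_{\mathrm{tors}}\to\bT$, mapping $E[N]$ onto $\frac1N\bZ/\bZ$ for every $N$, with the following properties.
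\begin{enumerate}
\item $\ord_ex(Q)$ and $\ord_ey(Q)$ are bounded as $Q$ ranges over the torsion points outside $E[2]$.
\item $\ord_ea(Q)=\kappa_e\,\varphi(\vartheta_e(Q))$ for all torsion points $Q\ne O,T$.
\end{enumerate}
Moreover, $\kappa_0>0$.
\end{lemma}

\begin{proof}
Write $\ord=\ord_e$, and let $\bC_e$ be the completion of $\overline F$. The $j$-invariant of $E$ has a pole at $e$. So Tate's uniformization \cite[Chapter~V]{Silverman94} gives $E(\bC_e)\cong\bC_e^\times/q^{\bZ}$ with $\ord q>0$. Define $\vartheta_e(z)=\ord z/\ord q$. The theta function
\[
\Psi(z)=(1-z)\prod_{i\ge1}(1-q^iz)(1-q^i/z)
\]
has simple zeros exactly on $q^\bZ$, and $\Psi(qz)=-z^{-1}\Psi(z)$.

Suppose that $z$ represents a nonzero torsion point and that $|\ord z|<\ord q$. If $\ord z=0$, then $z\ne1$ is a root of unity, so $\ord(1-z)=0$. It follows in all cases that
\begin{equation}\label{eq:theta}
\ord\Psi(z)=\min(0,\ord z).
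\end{equation}

Let $T'$ have order $2$, and represent it by $z'$ with $z'=-1$ or $(z')^2=q$. Comparing divisors, we see that $x-x(T')$ is a constant multiple of
\[
\Psi(-z)^2/\Psi(z)^2\qquad\text{or}\qquad z^{-1}\Psi(z/z')^2/\Psi(z)^2,
\]
respectively. Represent a torsion point $Q\ne O,T'$ by $z$ with $0\le\ord z<\ord q$. By \eqref{eq:theta}, $\ord(x(Q)-x(T'))$ is constant in the first case. In the second case it is a constant plus $\|\vartheta_e(Q)\|\ord q$. Since $y^2=\prod_{T'}(x-x(T'))$, this proves (1).

Taking $T'=T$, we get $\ord a(Q)=\gamma+\kappa_e\varphi(\vartheta_e(Q))$ for constants $\gamma$ and $\kappa_e\geq0$, where $\kappa_e=0$ unless $\vartheta_e(T)=1/2$. The identity $a(Q+T)a(Q)=1$ forces $\gamma=0$, which proves (2). Finally, $a=1/\lambda$ at the torsion point $(1,0)$, so $\kappa_0\ne0$.
\end{proof}

Regard $Q_m$ also as a homomorphism $\bT^3\to\bT$. For $m\ge0$ put
\[
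S_m\coloneqq\sum_{0\le i<m}\varphi\circ Q_i,\qquad S_{-m}\coloneqq-\sum_{-m\le i<0}\varphi\circ Q_i .
\]
If $P\in Y_n(\overline F)$ is a torsion point of $E^3$ and $e$ is a cusp, then \eqref{eq:iterates} and Lemma~\ref{lem:tate} give
\begin{equation}\label{eq:ordc}
\ord_ec_m(P)=\kappa_e\,S_m(\vartheta_e(P))\qquad(|m|\le n),
\end{equation}
where $\vartheta_e$ is applied coordinatewise.

\begin{lemma}\label{lem:weyl}
With respect to the Haar probability measure on $\bT^3$, and for $n\ge2$,
\[
\int\max(0,-S_n)\gg n^{1/2},\qquad\int\max_{|m|\le n}|S_m|\ll n^{1/2}\log n .
\]
\end{lemma}

\begin{proof}
For $i\ne j$, the map $(Q_i,Q_j)\colon\bT^3\to\bT^2$ is surjective. So the functions $\varphi\circ Q_i$ are pairwise orthogonal, and they are bounded by $1$. The Rademacher--Menshov inequality \cite{KS89} states that the maximal partial sum of $n$ such functions has $L^2$-norm $O(n^{1/2}\log n)$. This proves the second estimate.

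For the first, put
\[
G(\theta_1,\theta_2)=\sum_{0\le m<n}\exp\Bigl(2\pi\sqrt{-1}\,\bigl(m\theta_1+\tbinom m2\theta_2\bigr)\Bigr).
\]
The first Fourier coefficient of $\varphi$ is $-4/\pi^2$, so that of $S_n$ in the variable $\theta_0$ is $-4G/\pi^2$. Thus $\int|S_n|\ge4\pi^{-2}\int|G|$. We have $\int|G|^2=n$. We also have $\int|G|^4\le2n^2$, because an unordered pair of integers is determined by its sum and its sum of squares. By H\"older's inequality, $\int|G|\ge(n/2)^{1/2}$. Finally $\int S_n=0$, so $\int\max(0,-S_n)=\frac12\int|S_n|$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $U$ be a dense open subset, defined over $F$, of the generic fibre of $Y_n\to B$. For an odd prime $N$, put $\Omega_N\coloneqq U(\overline F)\cap E[N]^3$.
\begin{enumerate}
\item If $g\in\bC[Y_n]$, $P\in\Omega_N$ and $e\in B(\bC)$, then $\ord_eg(P)\ge0$.
\item For each cusp $e$, the points $\vartheta_e(P)$ with $P\in\Omega_N$ become equidistributed in $\bT^3$ as $N\to\infty$.
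\end{enumerate}
\end{lemma}

\begin{proof}
Reduction at $e\in B(\bC)$ is injective on torsion points. Hence the reduction of $P$ again lies in $Y_n$, which proves (1).

As $P$ runs over all of $E[N]^3$, the point $\vartheta_e(P)$ is uniformly distributed on $(\frac1N\bZ/\bZ)^3$. So for (2) it suffices to show that only $O(N^4)$ of these $N^6$ points lie outside $U$. The image of $E^3\setminus U$ under $(x_0,x_1,x_2)$ lies in a fixed hypersurface of $(\bP^1)^3$. This hypersurface contains $O(N^4)$ points of the grid $x(E[N])^3$, and each has at most $8$ preimages.
\end{proof}

\subsection{A lower bound for the mixed degrees}

Consider the intervals of integers
\[
I_1=[0,n),\qquad I_2=[4n,5n),\qquad I_3=[10n,13n),
\]
and put $\beta_\nu\coloneqq\sum_{m\in I_\nu}b_m\in\bC(Y)$. In the next two lemmas, intersection numbers are computed on models of the fourfold $Y$, and $n$ is large.

\begin{lemma}\label{lem:fibre}
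We have $[\lambda]\cdot[\beta_1]\cdot[\beta_2]\cdot[\beta_3]\gg n^9/\log n$.
\end{lemma}

\begin{proof}
This number is the degree of the rational map
\[
\psi=(1/\beta_1,1/\beta_2,1/\beta_3)\colon E^3\dashrightarrow(\bP^1)^3
\]
over $\overline F$. It is at least the number of points at which $\psi$ is defined, \'etale, and equal to $(0,0,0)$.

Choose $i\in I_1$, $j\in I_2$ and a prime $p\in[10n,12n]$, and put $k=i+p\in I_3$. By the prime number theorem there are $\gg n^3/\log n$ such triples $(i,j,k)$. Let $\Lambda\subseteq\bZ^3$ be the lattice spanned by $Q_i,Q_j,Q_k$. The kernel of the isogeny $(Q_i,Q_j,Q_k)$ of $E^3$ is
\[
\Pi=\operatorname{Hom}(\bZ^3/\Lambda,E(\overline F)).
\]
By \eqref{eq:det}, its order is $\det(Q_i,Q_j,Q_k)^2\ge n^6$.

Let $m\in I_1\cup I_2\cup I_3$ be different from $i,j,k$. By Lagrange interpolation, the coefficient of $Q_i$ in the expansion of $Q_m$ in terms of $Q_i,Q_j,Q_k$ is
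\[
\frac{(m-j)(m-k)}{(i-j)(i-k)} .
\]
Here $0<|m-j|<p$. Also $p\nmid m-k$, since $i$ and $k$ are the only integers in $[0,13n)$ congruent to $k$ modulo $p$. So the order $o$ of $2Q_m$ in $\bZ^3/\Lambda$ is divisible by $p$. As $E(\overline F)$ is divisible, $2Q_m$ maps $\Pi$ onto $E[o]$. Therefore the proportion of points of $\Pi$ that lie on $\Theta_m$ is $o^{-2}\le p^{-2}$.

There are at most $5n$ such indices $m$. So at least half of the points of $\Pi$ lie on none of these divisors $\Theta_m$. At such a point, exactly one summand of each $\beta_\nu$ has a pole. Since $b$ has a simple pole at $O$ and the isogeny is \'etale, $\psi$ is defined and \'etale there, with value $(0,0,0)$. Such a point also determines the triple $(i,j,k)$. Summing over all triples proves the lemma.
\end{proof}

\begin{lemma}\label{lem:half}
Put $M=[\lambda]+[\beta_1]+[\beta_2]+[\beta_3]$. Then $M^3\cdot[c_n]\gg n^{19/2}/\log n$.
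\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fibre}, $M^4\gg n^9/\log n$. So it suffices to show that every rational number $\alpha>4M^3\cdot[c_n]/M^4$ satisfies $\alpha\gg n^{1/2}$.

Take a normal projective model $\overline Y$ on which $\lambda$, the $\beta_\nu$ and $c_n$ are morphisms to $\bP^1$. Siu's inequality \cite[Theorem~2.2.15]{Laz04} says that a difference $M'-M''$ of nef classes on a fourfold is big if $(M')^4>4(M')^3\cdot M''$. Hence $\alpha M-[c_n]$ is represented by an effective $\bQ$-Cartier divisor.

Apply Lemma~\ref{lem:average} to $Y_{13n}$. Choose the open set $U$ so small that it is also open in the generic fibre of $\overline Y$ and avoids this effective divisor. The set $\Omega_N$ is Galois invariant. Its closure is a curve $\Upsilon_N\subseteq\overline Y$ with no component inside the divisor, so
\begin{equation}\label{eq:siu}
[c_n]\cdot\Upsilon_N\le\alpha\,M\cdot\Upsilon_N .
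\end{equation}
For each of our five functions $g$, counting poles on the normalization of $\Upsilon_N$ gives
\[
[g]\cdot\Upsilon_N=\sum_{e\in\bP^1(\bC)}\ \sum_{P\in\Omega_N}\max\bigl(0,-\ord_eg(P)\bigr).
\]
By Lemma~\ref{lem:average}(1), only the cusps contribute.

By Lemma~\ref{lem:tate}(1) and the ultrametric inequality, $\ord_e\beta_\nu(P)$ is bounded below by an absolute constant. Thus $M\cdot\Upsilon_N\le C|\Omega_N|$ with $C$ absolute. On the other hand, \eqref{eq:ordc} and Lemma~\ref{lem:average}(2) give
\[
\liminf_{N\to\infty}\frac{[c_n]\cdot\Upsilon_N}{|\Omega_N|}\ge\kappa_0\int\max(0,-S_n).
\]
By Lemma~\ref{lem:weyl} and \eqref{eq:siu}, $\alpha\gg n^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $K'=K(\eta_1,\ldots,\eta_s)$ be a purely transcendental extension of degree $s\ge0$. Let $f'$ be a birational self-map of a normal projective model of $K'$ whose action on $K'$ extends $\sigma$. Then
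\[
\liminf_{n\to\infty}\log_n\Phi_n(f')\ge19/2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:iterates}, $c_n=\sigma^n(w)/w$, and each $\beta_\nu$ has the form $\sigma^mu-\sigma^{m'}u$ with $0\le m,m'\le13n$. So by \eqref{eq:classes} and \eqref{eq:compare}, each factor of
\[
M^3\cdot[c_n]\cdot[w]\cdot[u]\cdot[\eta_1]\cdots[\eta_s]
\]
is dominated by a sum of boundedly many of the classes $H_m$ of $f'$ with $0\le m\le13n$. This product is therefore $\ll\Phi_{13n}(f')$. Computed on $\overline Y\times(\bP^1)^{s+2}$, it equals the number in Lemma~\ref{lem:half}. Since $\Phi_n(f')$ is nondecreasing in $n$, the proposition follows.
\end{proof}

\subsection{An upper bound for the growth}

For a subframe $Z\subseteq R_0$ and an integer $C\ge1$, put
\[
Z_n\coloneqq\sum_{|m|\le n}\sigma^mZ,\qquad J_n\coloneqq(Z_{Cn})^{Cn}\cdot\Span(c_m^{\pm1}:|m|\le n)^n .
\]
Note that $c_0=1$.

\begin{lemma}\label{lem:coefficients}
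For fixed $Z$ and $C$, we have $\dim J_n\ll n^{27/2}\log n$.
\end{lemma}

\begin{proof}
The elements of $\sigma^mZ$ are polynomials of bounded degree, with complex coefficients, in $\lambda$, $(\lambda(\lambda-1))^{-1}$, and the $x_i,y_i^{\pm1}$ with $|i-m|$ bounded. Together with \eqref{eq:iterates}, this gives an integer $C'\ge2$ such that
\[
J_n\subseteq H^0(Y,\Xi_n),\qquad\Xi_n\coloneqq C'n\sum_{|m|\le C'n}\Theta_m .
\]
Let $Y_*$ be the fibre of $Y$ over $\lambda=-1$. It is an abelian threefold on which $\Xi_n$ is ample. By Riemann--Roch and \eqref{eq:det},
\[
h^0(Y_*,\Xi_n)=\frac{(C'n)^3}{6}\sum_{|i|,|j|,|k|\le C'n}4^3\det(Q_i,Q_j,Q_k)^2\ll n^{12}.
\]
Filter $J_n$ by the order of vanishing along $Y_*$. Each graded piece embeds in $H^0(Y_*,\Xi_n)$. So it suffices to prove that a nonzero $g\in J_n$ vanishes along $Y_*$ to order $\nu\ll n^{3/2}\log n$.

Apply Lemma~\ref{lem:average} to $Y_{C'n}$, with $U=\{g\ne0\}$. Since $\Omega_N$ is Galois invariant, $\prod_{P\in\Omega_N}g(P)$ lies in $F^\times$. Hence
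\begin{equation}\label{eq:product}
\sum_{e\in\bP^1(\bC)}\ \sum_{P\in\Omega_N}\ord_eg(P)=0 .
\end{equation}
The function $g/(\lambda+1)^\nu$ is regular on $Y_{C'n}$. So by Lemma~\ref{lem:average}(1), the points $e\in B(\bC)$ contribute at least $\nu|\Omega_N|$ to \eqref{eq:product}. At a cusp $e$, Lemma~\ref{lem:tate}(1), equation \eqref{eq:ordc} and the ultrametric inequality give
\[
\ord_eg(P)\ge-C''n-n\kappa_e\max_{|m|\le n}|S_m(\vartheta_e(P))|,
\]
where $C''$ depends only on $Z$ and $C$. Divide \eqref{eq:product} by $|\Omega_N|$ and let $N\to\infty$. By Lemmas~\ref{lem:average}(2) and~\ref{lem:weyl},
\[
\nu\ll n+n\int\max_{|m|\le n}|S_m|\ll n^{3/2}\log n . \qedhere
\]
\end{proof}

Next we control the conjugates of the derivations.

\begin{lemma}\label{lem:frame}
If the subframe $Z\subseteq R_0$ is large enough, there is an integer $q\ge1$ such that, for all $|m|\le n$ and $1\le i\le5$,
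\begin{enumerate}
\item $\sigma^mv_i\sigma^{-m}\in\sum_l(Z_n)^4v_l$;
\item $v_i(\sigma^mw^{\pm1})\in(Z_n)^4\,\sigma^mw^{\pm1}$;
\item $v_i(Z_n)\subseteq(Z_{n+q})^{q+4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the rescaled basis $\mathbf v=(v_1,\,y_0v_2,\,y_1v_3,\,y_2v_4,\,v_5)^{\mathsf T}$, and write $\sigma\mathbf v\sigma^{-1}=G\mathbf v$. Since $\sigma$ preserves the grading of $R$ by powers of $w$, we have $G\in\mathrm{GL}_5(R_0)$ and $\sigma v_5\sigma^{-1}=v_5$. On $R_0$, the three middle entries of $\mathbf v$ are the translation-invariant vector fields along the fibres of $Y\to B$, and $\tau$ transforms them by an integer matrix. Also, $\sigma$ fixes $\lambda$. Thus $G$ and $G^{-1}$ are block upper triangular, with \emph{constant} diagonal blocks of sizes $1,3,1$.

Let $Z$ contain the entries of $G^{\pm1}$, the functions $x_0,y_0^{\pm1},y_1^{\pm1},y_2^{\pm1}$, and generators of $\bC[B]$. The transition matrices between $\mathbf v$ and $\sigma^m\mathbf v\sigma^{-m}$, in both directions, are products of matrices $\sigma^l(G^{\pm1})$ with $|l|\le n$. Each term in an entry of such a product has at most two factors from off-diagonal blocks. So the entries lie in $(Z_n)^2$. Undoing the rescaling, we find that the transition matrices between $(v_i)_i$ and $(\sigma^mv_i\sigma^{-m})_i$ have entries in $(Z_n)^4$.

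This proves (1). It also shows that
\[
v_i(\sigma^mg)\in\sum_l(Z_n)^4\,\sigma^m(v_lg)\qquad(g\in R).
\]
Taking $g=w^{\pm1}$ gives (2). The translates of $Z$ generate $R_0$, so $\sum_lv_l(Z)\subseteq(Z_q)^q$ for some $q$. Taking $g\in Z$ then gives (3).
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\GK A\le41/2+\ell$ and $\GK A_0\le33/2$.
\end{proposition}

\begin{proof}
Take $Z$ as in Lemma~\ref{lem:frame}, with $b_0\in Z$. The algebra $A$ is generated by $Z$, $w^{\pm1}$, the $z_i^{\pm1}$, the $v_i$, and $t^{\pm1}$. In a word of length at most $n$, move the powers of $t$ to the right. By Lemma~\ref{lem:frame}(1), what remains is a linear combination of products of at most $n$ factors of the forms
\[
g\in Z_n,\qquad(c_mw)^{\pm1}\ \ (|m|\le n),\qquad z_i^{\pm1},\qquad g\,v_i\ \ (g\in(Z_n)^4).
\]

Now move the derivations to the right by the Leibniz rule, starting with the rightmost one. Each derivation either survives or differentiates a single factor. By Lemma~\ref{lem:frame}(2) and (3), one differentiation adds at most $q+4$ factors from a space $Z_{n'}$, and increases $n'$ by at most $q$. There are at most $n$ differentiations, and the $v_i$ commute. So, with $C=q+8$, the word lies in the sum of the spaces
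\[
J_n\cdot w^{e_0}\,z_1^{e_1}\cdots z_\ell^{e_\ell}\,v_1^{k_1}\cdots v_5^{k_5}\,t^{k_0},
\]
where all exponents have absolute value at most $n$. There are $O(n^{7+\ell})$ such spaces. Lemma~\ref{lem:coefficients} gives $\GK A\le7+\ell+27/2$.

For $A_0$, note that $\sigma^mu\in u+Z_n$ for $|m|\le n$. So words of length at most $n$ in $Z$, $w^{\pm1}$, $u$ and $t^{\pm1}$ lie in a sum of $O(n^3)$ spaces $J_nw^{e_0}u^{e_1}t^{k_0}$. Hence $\GK A_0\le3+27/2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:formula}, and Corollary \ref{cor:aut}}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Put $D=K(t;\sigma)$. Let $\underline\alpha$ and $\overline\alpha$ be the lower and upper limits of $\log_n(n^d\Phi_n)$. Since $\Vol(\Gamma_n)\le n^d\Phi_n$, we have $\lplov(f)\le\underline\alpha$ and $\plov(f)\le\overline\alpha$. So it suffices to prove that
\[
1+\underline\alpha\le\Ld D\le1+\lplov(f),\qquad1+\overline\alpha\le\Tdeg D\le1+\plov(f).
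\]

We begin with the upper bounds. Let $V$ be any subframe of $D$. There are $b\in D^\times$, an integer $e\ge1$ and a subframe $Z\subseteq K$ with $bV\subseteq\bigoplus_{i=1}^eZt^i$. Then
\[
(\bk+bV)^n\subseteq\bigoplus_{i=0}^{en}Z\cdot\sigma Z\cdots\sigma^{en-1}Z\cdot t^i .
\]
Choose an effective very ample divisor $H'$ with $Z\subseteq H^0(X,H')$. On a suitable model, the product $Z\cdots\sigma^{en-1}Z$ lies in $H^0(\Delta)$, where $\Delta=\sum_{0\le m<en}(f^m)^*H'$. The system $|\Delta|$ is base-point free and defines a birational morphism onto its image. The degree of a nondegenerate variety exceeds its codimension, so $h^0(\Delta)\le\Delta^d+d\ll\Vol(\Gamma_{en})$. Therefore
\[
\dim(\bk+bV)^n\ll n\Vol(\Gamma_{en}).
\]
This gives $\Tdeg D\le1+\plov(f)$. Since $\Vol(\Gamma_n)$ is nondecreasing, Lemma~\ref{lem:basic}(2) also gives $\Ld D\le1+\lplov(f)$.

The bound $\Ld D\ge1+\underline\alpha$ is Corollary~\ref{cor:VDI}. For the remaining bound, let $b\in D^\times$ and $U=\bk+bV_0$, and suppose that $\dim U^N\le N^\delta$ for all large $N$. Take $p,\varepsilon>0$ with $p+2\varepsilon<\overline\alpha$. There are arbitrarily large $n$ with $n^d\Phi_n\ge n^{p+2\varepsilon}$. For such an $n$ put $N=\lceil n^{1+3\varepsilon}\rceil$.

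If $\dim V_0U^i>(1+n^{-1-2\varepsilon})\dim U^i$ for all $i<N$, then Lemma~\ref{lem:basic}(1) gives $\dim U^N\ge2^{n^\varepsilon}$. This is impossible for large $n$. So Theorem~\ref{thm:iso} applies to some $W=U^i$ with $i<N$, and
\[
n^{p+1}/6\le\dim U^N\le N^\delta .
\]
Thus $\delta\ge(p+1)/(1+3\varepsilon)$. Letting $\varepsilon\to0$ and $p\to\overline\alpha$, we get $\delta\ge1+\overline\alpha$. As $b$ was arbitrary, $\Tdeg D\ge1+\overline\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
For such an automorphism, $\Vol(\Gamma_n)\asymp n^{\plov(f)}$ by \cite{Keeler00,LOZ25}, and $\plov(f)\ge d+k(k+2)/4$ by \cite[Theorem~1.1]{HJ26}. So the first assertion follows from Theorem~\ref{thm:formula}. The lower transcendence degree does not increase on passing to a division subalgebra \cite[Theorem~2.4]{Zhang98}. So the second assertion follows from Lemma~\ref{lem:basic}(3).
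\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ be the finitely generated noetherian domain in \eqref{eq:A}, and let $D$ be its quotient division algebra. Write $z=(z_1,\ldots,z_\ell)$.

We first show that $A$ is simple and that $D$ has centre $\bC$. The ring of differential operators of a smooth irreducible complex affine variety is simple \cite[Chapter~15]{MR01}, so the union $\sD$ is simple. Its centre is a field of countable dimension over $\bC$, and hence equals $\bC$. Consequently every ideal of $\sD[z^{\pm1}]$ is generated by an ideal of $\bC[z^{\pm1}]$. The monomials in $z$ are eigenvectors of $\sigma$ with distinct eigenvalues, so $\sD[z^{\pm1}]$ has no nonzero proper $\sigma$-stable ideal.

The units of $\sD[z^{\pm1}]$ have order zero, so they commute with $R$. Since $\sigma$ has infinite order on $R$, no nonzero power of $\sigma$ is inner. These two properties imply that the skew Laurent ring $A$ is simple \cite[Theorem~1.8.5]{MR01}. If $g\in D$ is central, then $\{h\in A:gh\in A\}$ is a nonzero ideal, so $g\in A$. The centre of $D$ thus has countable dimension over $\bC$, and equals $\bC$.

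We now compute the dimensions. Filter $A$ by the order of differential operators. Then
\[
\gr A=R[\xi_1,\ldots,\xi_5,z^{\pm1}][t^{\pm1};\sigma]\subseteq K'(t;\sigma),
\]
where $\xi_i$ is the symbol of $v_i$, and $K'=\bC(Y)(w,\xi_1,\ldots,\xi_5,z)$ has transcendence degree $10+\ell$.

The derivation $\zeta=2(y_0v_2+y_1v_3+y_2v_4)$ is the vector field of translation in the coordinate $P_0$. So it commutes with $\sigma$ on $R_0$. Its conjugate $\sigma\zeta\sigma^{-1}$ kills $\sigma w=a_0w$, and $\zeta(a_0)/a_0=4b_0$. Therefore
\[
\sigma\zeta\sigma^{-1}=\zeta-4b_0v_5 .
\]
It follows that the element $u=-(y_0\xi_2+y_1\xi_3+y_2\xi_4)/(2\xi_5)$ of $K'$ satisfies $\sigma u=u+b_0$. This identifies the field $K$ of \eqref{eq:f}, compatibly with $\sigma$, with a subfield of $K'$. The extension $K'=K(\xi_1,\xi_3,\xi_4,\xi_5,z)$ is purely transcendental.

Choose generators $h_1,\ldots,h_r$ of $K'$ that are symbols of elements $\tilde h_i\in\sD[z^{\pm1}]$. By Proposition~\ref{prop:lower} and Corollary~\ref{cor:VDI}, the subframe $\Span(1,t,h_1,\ldots,h_r)$ of $K'(t;\sigma)$ satisfies \eqref{eq:VDI} whenever
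\[
1\le\delta<1+(10+\ell)+\frac{19}2=\frac{41}2+\ell .
\]
By \eqref{eq:gr}, the subframe $\Span(1,t,\tilde h_1,\ldots,\tilde h_r)$ satisfies the same inequality for all $W\subseteq A$, and hence for all $W\subseteq D$. Together with Lemma~\ref{lem:basic}(3) and Proposition~\ref{prop:upper}, this gives
\[
\frac{41}2+\ell\le\Ld D\le\Tdeg D\le\GK A\le\frac{41}2+\ell . \qedhere
\]
\end{proof}

\begin{remark}
The map \eqref{eq:f} already gives a fractional value without derivations. The quotient ring of $A_0$ is $K(t;\sigma)$. So Theorem~\ref{thm:formula} and Propositions~\ref{prop:lower} and~\ref{prop:upper} show that
\[
\Ld K(t;\sigma)=\Tdeg K(t;\sigma)=\plov(f)+1=33/2 .
\]
The centre of this skew field contains $\lambda$, however, whereas Theorem~\ref{thm:main} measures dimension over the centre.
\end{remark}

We have not tried to minimize the constant $41/2$. The denominator $2$ reflects square-root cancellation in Lemma~\ref{lem:weyl}, and the construction produces no other denominator. This suggests the following problem.

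\begin{question}
Let $D$ be the quotient division algebra of a finitely generated domain of finite Gelfand--Kirillov dimension. Does $\Ld D$ always lie in $\frac12\bZ$? Is it at least rational?
\end{question}

By Theorem~\ref{thm:formula}, the case $D=K(t;\sigma)$ is a question about the mixed degrees of birational maps of zero entropy.

\end{document}
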